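\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator*{\colim}{colim}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\title{Topology of Spaces of Integrable Twistor Structures\\ on Six-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the space of conformal structures on a closed oriented four-manifold whose twistor space is a complex threefold with vanishing obstruction group. Taubes showed that anti-self-dual structures exist after taking the connected sum with enough copies of $\CPb$. We prove that in the limit the space of unobstructed ones is weakly contractible. More generally, integrability of twistor spaces satisfies the relative parametric h-principle after stabilization. We deduce the analogue of the Madsen--Weiss theorem: the stable homology of the moduli space of simply connected unobstructed twistor spaces is that of $\Omega^\infty_0\mathrm{MTSO}(4)$. The argument includes a short, self-contained proof of Taubes's theorem.
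\end{abstract}

\section{Introduction}

Yau asked whether integrability imposes any condition on a closed almost complex manifold of dimension six or more. The six-sphere has recently been given a complex structure \cite{Al,En}, but the general question remains. With this problem in mind, Granja and Milivojevi\'c \cite{GM} computed the rational homotopy type of the space of almost complex structures on a large class of six-manifolds. One would like to know how the subspace of integrable structures compares. Does it have topology of its own, or can every family of almost complex structures be pushed into it? We answer this question, after stabilization, for the structures that come from twistor theory.

Let $M$ be a closed oriented four-manifold. A conformal structure on $M$ determines an almost complex structure on the positive twistor space $Z_+(M)$. It is integrable exactly when the conformal structure is anti-self-dual, that is, when $W^+=0$ \cite{AHS}. We call an anti-self-dual structure \emph{regular} if $H^2(Z_+(M),\Theta)=0$, and we write $\A(M)$ for the space of regular structures. Thus $\A(M)$ is a space of integrable structures inside a contractible space of almost complex ones. It is often empty. On the other hand, Taubes \cite{T92} proved that $M\#n\CPb$ has anti-self-dual structures for all large~$n$.

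The gluing theorems of Donaldson--Friedman \cite{DF} and Floer \cite{Fl} carry a compact family in $\A(M)$ to a family in $\A(M\#\CPb)$. Our first main result (Theorem~\ref{main} and Corollary~\ref{contractible}) is that \emph{every compact family becomes null-homotopic after finitely many such steps}. The same holds with $\CPb$ replaced by any regular manifold which is not conformally flat. More generally, every bundle of four-manifolds with a framed section over a finite complex stably carries a family of regular structures, and this family is stably unique up to homotopy. The stable classification of families of regular twistor spaces is therefore the same as that of smooth bundles of four-manifolds.

Our second main result (Theorem~\ref{mumford}) combines this with a theorem of Galatius and Randal-Williams \cite{GRW} to compute the stable homology of the moduli space of simply connected regular twistor spaces. Rationally, the stable cohomology is the polynomial algebra on the fiber integrals
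\[
\kappa_{a,b}=\int_{Z_+} c_1^{2a+1}c_2^{\,b},\qquad a+b\ge2 .
\]
This is the counterpart, for these non-K\"ahler threefolds, of Mumford's conjecture for curves \cite{MW}.

Moduli spaces of anti-self-dual structures are understood locally \cite{KK}, and globally in a few small cases such as \cite{Po}. We know of no earlier general result on their connectedness or higher homotopy. For instantons and for rational maps, results of the present kind go back to Atiyah--Jones \cite{AJ}, Segal \cite{Se} and Taubes \cite{T89}. The view of \cite{T92} as a form of the h-principle appears in Gromov's essay \cite{Gr}.

The idea that a small summand acts as a point source for $W^+$, and that many summands can cancel a given $W^+$, is due to Taubes \cite{T92}; see also \cite{DF}. His proof first reduces the curvature and then removes the obstructions coming from small eigenvalues, with choices adapted to the metric at each stage. We instead enlarge $M$ until it is nearly flat and place the same cluster of summands at every point of a net. The sources in each cluster sum to zero, and the sizes of the summands serve as unknowns. This resembles the balancing conditions of \cite{AP}, but here it is imposed locally. The linearized equation can then be solved with the Euclidean Green's function alone, uniformly in the size of $M$ and in all parameters.

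Our results concern complex structures of twistor type and do not settle Yau's question. They describe the limit under stabilization, and we obtain no stable range.

\subsection*{Notation and conventions}

The four-manifolds $M$ and $X$ are closed, connected and oriented. We write $\Diff(M,\Delta)$ for the group of diffeomorphisms that fix a neighborhood of a chosen disc $\Delta\subset M$ pointwise. Parameter spaces $P$ are finite CW complexes. A \emph{regular family} on an $M$-bundle over $P$ is a section of the associated bundle with fiber $\A(M)$, which has the $C^\infty$ topology. Homotopies of regular families are through regular families.

We fix $\alpha\in(0,1)$ and a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. H\"older spaces, weighted or not, are the completions of the smooth compactly supported sections. With this convention the operators below are uniformly bounded and strongly continuous in the parameters. The fixed points of the resulting contractions therefore depend continuously on the parameters.

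\section{Preliminaries}

For a metric $g$ and a trace-free symmetric endomorphism $h$ of the tangent bundle, put $g_h=g(e^h\cdot,\cdot)$. Each conformal class contains exactly one such metric. We regard $W^+$ as an endomorphism of $\Lambda^+$, so that it is a section of the rank five bundle $V=S^2_0\Lambda^+$. Let $F_g(h)\in\Gamma(V)$ be $W^+(g_h)$, carried back to $g$ by the isometry $e^{h/2}$. This second order operator is conformally covariant:
\begin{equation}\label{cov}
F_{f^2g}=f^{-2}F_g .
\end{equation}
Let $D_g=dF_g(0)$, and let $L_gv$ be the trace-free part of the Lie derivative of $g$ along a vector field $v$. For the Euclidean metric $g_{\rm E}$ we write $F_{\rm E}$, $D_{\rm E}$ and $L_{\rm E}$.

We recall the following from \cite{DF,Fl,KK}. The symbols of $L_g$ and $D_g$ form a short exact sequence. If $W^+(g)=0$, then $D_gL_g=0$, and the complexified cokernel of $D_g$ is $H^2(Z_+(M),\Theta)$. So an anti-self-dual structure is regular exactly when $D_g$ is onto. The Fubini--Study structure on $\CPb$, whose twistor space is the flag manifold, is regular.

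Each manifold below comes with a positive function $r$ such that $r^{-2}g$ has bounded geometry and $\log r$ has bounded derivatives. Near a puncture, $r$ is the distance to it. Let $|h|_x$ be the $C^{6,\alpha}$ norm of $h$ on the unit ball about $x$ in the metric $r^{-2}g$. For $\eta\in\Gamma(V)$, let $|\eta|_x$ be the $C^{4,\alpha}$ norm of $r^2\eta$ on that ball. In both cases put
\[
\|\cdot\|_\beta=\sup_x\, r(x)^\beta\,|\cdot|_x .
\]
\emph{The notation $O(\,\cdot\,)$ for tensors and operators refers to these local norms.} By \eqref{cov}, the derivatives of $F_g$ are bounded on bounded sets in the local norms. In particular,
\begin{equation}\label{lip}
\big(dF_g(h)-dF_g(h')\big)k=O\big(|h-h'|\,|k|\big).
\end{equation}

Our solutions will at first be of class $C^{6,\alpha}$. The next lemma, applied also to homotopies, shows that this makes no difference.

\begin{Lemma}\label{smooth}
A regular family of class $C^{6,\alpha}$ over $P$ which is smooth over a subcomplex $Q$ can be approximated in $C^{6,\alpha}$, relative to $Q$, by smooth regular families.
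\end{Lemma}

\begin{proof}
Write the family as $g_k$, where $g$ is a nearby family of smooth metrics. The fourth order elliptic operator $dF_g(k)D_g^*$ is close, as a map $C^{4,\alpha}\to C^{0,\alpha}$, to the invertible operator $DD^*$ of the given structure. By Schauder theory it is invertible as a map $C^{8,\alpha}\to C^{4,\alpha}$. Keeping $g$ fixed, approximate $k$ by a smooth family $k'$ equal to $k$ over $Q$. The implicit function theorem gives a small solution $u$ of $F_g(k'+D_g^*u)=0$, which vanishes over $Q$. This equation is elliptic with smooth data, so $u$ is smooth.
\end{proof}

\begin{Lemma}\label{weights}
Let $G$ be a pseudodifferential operator of order $-2$ on a four-manifold with finitely many punctures. The following hold on compact sets, for $\eta$ supported in a fixed compact set.
\begin{enumerate}
\item[$(i)$] If $0<\beta<2$, then $\|G\eta\|_\beta\le C\|\eta\|_\beta$.
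\item[$(ii)$] If $\|\eta\|_{-3/2}\le1$, then near each puncture $G\eta$ is the sum of an affine function with bounded coefficients and a term $O(r^{3/2})$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\|\eta\|_\beta\le1$. Near a puncture, split $\eta$ into pieces $\eta_s$ supported in the dyadic annuli $r\sim s$. The $L^1$ norm of $\eta_s$ is at most $Cs^{2-\beta}$, and the $l$-th derivatives of the kernel of $G$ are bounded by $C\operatorname{dist}^{-2-l}$. Hence:
\begin{itemize}
\item for $r\gg s$, we have $G\eta_s=O(s^{2-\beta}r^{-2})$;
\item for $r\sim s$, we have $G\eta_s=O(s^{-\beta})$, by the rescaled Schauder estimate;
\item for $r\ll s$, the $l$-th ordinary derivatives of $G\eta_s$ are at most $Cs^{-\beta-l}$.
\end{itemize}
Summing over $s$ proves $(i)$. For $\beta=-3/2$, the first order Taylor polynomials of the $G\eta_s$ have a convergent sum. After subtracting them, the terms with $s\ge r$ contribute $O(r^2s^{-1/2})$ and those with $s\le r$ contribute $O(rs^{1/2})$. These sum to $O(r^{3/2})$.
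\end{proof}

\begin{Lemma}\label{inverse}
If $g$ is regular, then on the complement of a finite set $D_g$ has a right inverse which is bounded for $\|\cdot\|_{-3/2}$.
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{weights}$(ii)$ to $G=D_g^*(D_gD_g^*)^{-1}$. Every $1$-jet of a trace-free symmetric tensor is the $1$-jet of some $L_gv$, by the linearized form of the existence of normal coordinates. Choose $v$, linearly in $\eta$, to match the affine parts of $G\eta$ at the punctures. Then $\eta\mapsto G\eta-L_gv$ is the required inverse.
\end{proof}

\section{Connected sums in families}

In this section we describe the effect of a small summand on $W^+$, and we put the usual gluing construction \cite{DF,Fl,KS} in the form needed for families.

\subsection{The summand and its charge}

From now on we fix a manifold $X$ with a regular structure which is not conformally flat, and a point $x_0\in X$ at which $W^-\neq0$. The basic example is $X=\CPb$.

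Take normal coordinates $x\in\R^4=\mathbb H$ at $x_0$ and put $y=x^{-1}$. After rescaling, the conformal class of $X^\circ=X\setminus\{x_0\}$ is given on $|y|\ge\frac12$ by $(g_{\rm E})_b$, where
\[
b=b_0+O(r^{-3}),\qquad b_0\text{ is homogeneous of degree }-2 .
\]
Here $r=|y|$ for $|y|\ge1$, and $r$ takes values in $[\frac12,1]$ elsewhere. Let $D_X$ be the linearized operator on $X^\circ$.

\begin{Lemma}\label{model}\quad
\begin{enumerate}
\item[$(i)$] $D_X$ has a right inverse which is bounded for $\|\cdot\|_{3/2}$.
\item[$(ii)$] There is a solution $\nu$ of $D_X\nu=0$ with $\nu=b_0+O(r^{-3})$.
\item[$(iii)$] As distributions on $\R^4$, we have $D_{\rm E}b_0=q\,\delta_0$ for some nonzero $q\in S^2_0\Lambda^+\R^4$.
\end{enumerate}
\end{Lemma}

\begin{proof}
$(i)$ This is Lemma~\ref{inverse} together with \eqref{cov}, since $r=|x|^{-1}$.

$(ii)$ Take $\nu=Lv$, where $v$ equals $-\frac12\sum y_i\partial_{y_i}$ near infinity.

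$(iii)$ The leading term of the equation $F_{\rm E}(b)=0$ says that $D_{\rm E}b_0=0$ away from the origin. The tensor $b_0$ is locally integrable, so $D_{\rm E}b_0$ is a distribution supported at the origin and homogeneous of degree $-4$. It therefore has the form $q\delta_0$.

Suppose that $q=0$. The Fourier transform of $b_0$ is smooth away from $0$, is homogeneous of degree $-2$, and takes values in the kernel of the symbol of $D_{\rm E}$. By exactness, it is the image under the symbol of $L_{\rm E}$ of a function homogeneous of degree $-3$. That function is locally integrable, so $b_0=L_{\rm E}v$ for a vector field $v$ which is smooth away from $0$. The linearized Weyl tensor of $b_0$ then vanishes, and the Weyl tensor of $(g_{\rm E})_b$ has pointwise norm at most $C|y|^{-5}$. But by conformal covariance this norm is asymptotic to $|W^-(x_0)|\,|y|^{-4}$, a contradiction.
\end{proof}

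We call $q$ the \emph{charge} of the summand. The distribution $D_{\rm E}(\chi(r)b_0)$ has total integral zero, so
\begin{equation}\label{charge}
\int_{\R^4\setminus0}D_{\rm E}\big(\chi(r)b_0\big)=-q .
\end{equation}

\subsection{Grafting}

Let $g$ be any metric on $M$. An \emph{adapted chart} is an oriented chart $\{|y|\le3\}$ in which the conformal class is that of $(g_{\rm E})_a$ with $a=O(r^2)$, where $r=|y|$. Normal charts are adapted. Two adapted charts with the same $1$-jet are joined, after shrinking, by a straight line of adapted charts. So up to homotopy, a collection of disjoint adapted charts is the same as a collection of distinct framed points.

Given such a chart and a small \emph{scale} $\eps$, replace $\{|y|\le\eps\}$ by the part $\{r\le1\}$ of $X^\circ$, shrunk by the factor $\eps$. On $\eps\le|y|\le3$ use the conformal class with exponent
\[
\big(1-\chi(r/\eps)\big)a+B,\qquad B=\chi(r)\,b(y/\eps).
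\]
Doing this in $n$ disjoint charts, with scales $\eps_1,\dots,\eps_n$, gives a conformal class $\hat g$ on $M\#nX$. The function $r$ is multiplied by $\eps_i$ on the $i$-th inserted piece, and is taken between $2$ and $3$ outside the balls $|y|\le2$. The geometry of $r^{-2}\hat g$ is then bounded independently of the scales. In each chart,
\begin{equation}\label{compare}
D_{\hat g}=D_g+O(\eps^2r^{-2})\quad(r\ge\eps),\qquad D_{\hat g}=D_X+O(r^2)\quad(r\le1).
\end{equation}
On the punctured chart define the \emph{source}
\begin{equation}\label{source}
\sigma=dF_{\rm E}(a)\big(\chi(r)b_0\big)=D_{\rm E}\big(\chi(r)b_0\big)+O(|a|\,r^{-2}).
\end{equation}
The first term on the right is supported in $1\le r\le2$, so $\sigma=O(1)$.

\begin{Lemma}\label{error}
$W^+(\hat g)$ vanishes on the inserted piece, and for $r\ge\eps$ we have
\[
W^+(\hat g)=W^+(g)+\eps^2\sigma+O(\eps^3r^{-1}).
\]
\end{Lemma}

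\begin{proof}
For $\eps\le r\le2\eps$ each term is $O(\eps^2)$. For $r\ge2\eps$, Taylor's formula gives
\[
F_{\rm E}(a+B)=F_{\rm E}(a)+F_{\rm E}(B)+\big(dF_{\rm E}(a)-D_{\rm E}\big)B+O\big(|a|\,|B|^2\big).
\]
We have $B=\eps^2\chi b_0+O(\eps^3r^{-3})$ and $a=O(r^2)$. The term $F_{\rm E}(B)$ vanishes for $r\le1$ and equals $\eps^2D_{\rm E}(\chi b_0)+O(\eps^3)$ for $r\ge1$. Substituting gives the claim.
\end{proof}

Now let $g$ be a regular family on a bundle over $P$, with $n$ disjoint families of adapted charts. The scales may be any small continuous functions on $P$. They range over a contractible set, so the bundle of connected sums is well defined up to a canonical homotopy class of isomorphisms. Put $w=(r+\eps_i/r)^{3/2}$ on the $i$-th chart and inserted piece, and $w=1$ elsewhere. Let
\[
\|\cdot\|_*=\sup_x\, w(x)^{-1}|\cdot|_x .
\]
We call an anti-self-dual family \emph{$\tau$-close} if it has the form $\hat g_h$ with all $\eps_i\le\tau$ and $\|h\|_*\le\tau$.

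\begin{Proposition}\label{graft}
For all sufficiently small $\tau$, there exist $\tau$-close families. They are regular, and any two are homotopic. Their homotopy class commutes with pullback, and depends only on the homotopy class of $g$ and of the framed points. It is the same whether the $n$ summands are inserted at once or one after another.
\end{Proposition}

\begin{proof}
Split a section $\eta$ into a part supported in $r\ge\eps_i^{1/2}$ and parts supported in $r\le2\eps_i^{1/2}$. Solve for the first with Lemma~\ref{inverse} and for the others with Lemma~\ref{model}$(i)$. Cut off the first solution at $r\sim\eps_i^{3/4}$ and the others at $r\sim\eps_i^{1/4}$. At these places the solutions are $O(\eps_i^{3/4}w)\|\eta\|_*$. By \eqref{compare}, the remaining errors are $O(\eps_i^{1/2}w)\|\eta\|_*$. A Neumann series gives a right inverse $T$ of $D_{\hat g}$, bounded for $\|\cdot\|_*$ uniformly in all the scales.

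By Lemma~\ref{error}, $\|W^+(\hat g)\|_*\le C\max\eps_i^{5/4}$. Since $w$ is bounded, \eqref{lip} and the contraction principle apply. For every $h$ with $\|h\|_*\le\tau$ they give a unique small $\eta$ with $F_{\hat g}(h+T\eta)=0$, and this solution is regular. If $h$ is already a solution, then $\eta=0$. Taking $h=0$ and very small scales proves existence. Applying the construction to $sh$, for $0\le s\le1$, joins any $\tau$-close family to the solution obtained from $h=0$. That solution depends continuously on the scales, so all $\tau$-close families are homotopic. Compatibility with pullback follows, and homotopy invariance follows by working over $P\times[0,1]$.

For the last assertion, take a smooth $\tau'$-close family $\hat g_{h'}$ for the first $n-1$ charts, with $\tau'\ll\tau$. The $1$-jet of $h'$ at the center of the last chart can be removed by a quadratic change of coordinates. Cut this off to a diffeomorphism supported in that chart and $O(\tau')$-close to the identity. After pulling back by it, the last chart is adapted, and $h'=O(\tau'r^2)$ there. Now insert the last summand with a sufficiently small scale and correction. The result is $C\tau'$-close for all $n$ charts.
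\end{proof}

We call this homotopy class the \emph{graft} of the family. Suppose that $E\to P$ has structure group $\Diff(M,\Delta)$. Using $n$ fixed framed points of $\Delta$, we obtain a bundle $E\#nX$, with a smaller disc in place of $\Delta$. A regular family $c$ on $E$ has a graft $c\#nX$ on this bundle.

\section{On the homotopy type of the space of regular structures}

In this section we drop the assumption that the metrics on $M$ are anti-self-dual. Let $g_p$, $p\in P$, be any family of metrics on $M$, and put $g=R^2g_p$ with $R$ large. \emph{All constants below are independent of $p$ and $R$.} On a ball of any fixed radius, $g$ differs from $g_{\rm E}$ in normal coordinates by $O(R^{-2})$, with all derivatives.

The icosahedral group acts irreducibly on $S^2_0\R^3$. So there is a finite subgroup $\{A_1,\dots,A_m\}$ of ${\rm SO}(4)$ which acts irreducibly on $S^2_0\Lambda^+\R^4$. Since $q\ne0$,
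\begin{equation}\label{neutral}
\sum_iA_iq=0,\qquad\text{and the }A_iq\text{ span }S^2_0\Lambda^+\R^4 .
\end{equation}

The metrics $g_p$ are uniformly equivalent. We can therefore choose points $z_j\in M$, independent of $p$, which are at least $100m$ apart for $g$ and whose balls of some bounded radius cover $M$. Choose a partition of unity $\psi_j$ with bounded derivatives, supported in balls of bounded radius about the $z_j$. Choose a frame at each $z_j$ and orthonormalize it, obtaining normal coordinates $y_j$ which depend continuously on $p$.

Near $z_j$ we place $m$ normal charts $y_{j1},\dots,y_{jm}$. The $i$-th is centered at $y_j=(10i,0,0,0)$, and its frame is the transported frame of $z_j$ rotated by $A_i$. We puncture $M$ at the centers. Let $\sigma_{ji}$ be the sources of these charts. By \eqref{charge} and \eqref{source}, in the coordinates $y_j$ we have
\begin{equation}\label{integral}
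\int\sigma_{ji}=-A_iq+O(R^{-2}).
\end{equation}

The following lemma is the main step. It requires nothing of the cokernel or the spectrum of $D_g$.

\begin{Lemma}\label{bulk}
Let $\beta\in\{\frac12,\frac32\}$. The following hold for all large $R$, continuously in $p$.
\begin{enumerate}
\item[$(i)$] Every $\eta$ on the punctured manifold can be written as
\[
\eta=D_gu+\sum t_{ji}\sigma_{ji},\qquad \|u\|_\beta+\max|t_{ji}|\le C\|\eta\|_\beta ,
\]
where $u$ and the real numbers $t_{ji}$ depend linearly on $\eta$.
\item[$(ii)$] There are $\lambda_{ji}\in[\frac12,\frac32]$ and $u_0$ with $\|u_0\|_\beta\le C$ such that
\[
D_gu_0+\sum\lambda_{ji}\sigma_{ji}=0 .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $G=D_{\rm E}^*(D_{\rm E}D_{\rm E}^*)^{-1}$. This right inverse of $D_{\rm E}$ is convolution with a kernel which is smooth away from $0$ and homogeneous of degree $-2$.

$(i)$ Let $\|\eta\|_\beta=1$. Since $\beta<2$, the $\psi_j\eta$ have bounded $L^1$ norms. By \eqref{neutral} and \eqref{integral}, there are bounded numbers $t_{ji}$ such that
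\[
\eta_j=\psi_j\eta-\sum_it_{ji}\sigma_{ji}
\]
has integral zero in the coordinates $y_j$. We take the solution of least Euclidean norm, which is linear in $\eta$. For a large radius $\rho$ put
\[
u=\sum_j\chi\big(|y_j|/\rho\big)\,G\eta_j .
\]
If $R$ is large compared with $\rho$, then each point of $M$ lies in at most $C\rho^4$ of the balls $|y_j|\le2\rho$. Lemma~\ref{weights}$(i)$ gives $\|u\|_\beta\le C_\rho$.

Because $\eta_j$ has integral zero, the $l$-th derivatives of $G\eta_j$ are at most $C|y_j|^{-3-l}$ outside a ball of bounded radius. So the cutoff changes $D_{\rm E}G\eta_j=\eta_j$ by $O(\rho^{-5})$, and the sum of these errors is $O(\rho^{-1})$. Replacing $D_{\rm E}$ by $D_g$ costs at most $C_\rho R^{-2}$. Hence
\begin{equation}\label{approx}
\Big\|\eta-D_gu-\sum t_{ji}\sigma_{ji}\Big\|_\beta\le C\rho^{-1}+C_\rho R^{-2}.
\end{equation}
Fix $\rho$ so that the first term is at most $\frac14$. For large $R$ the second term is also at most $\frac14$, and a Neumann series proves $(i)$.

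$(ii)$ Run the same construction for $\eta=\sum\sigma_{ji}$, with $\sum_i\sigma_{ji}$ in place of $\psi_j\eta$ and with a new radius $\rho$. By \eqref{neutral} and \eqref{integral}, the numbers $t_{ji}$ are now $O(R^{-2})$. Remove the error in \eqref{approx} by part $(i)$, whose constant is already fixed. This gives
\[
\sum\sigma_{ji}=D_gu'+\sum t'_{ji}\sigma_{ji},\qquad |t'_{ji}|\le C\rho^{-1}+C_\rho R^{-2},\qquad \|u'\|_\beta\le C_\rho .
\]
Fix $\rho$ so that $|t'_{ji}|\le\frac12$ for all large $R$. Put $u_0=-u'$ and $\lambda_{ji}=1-t'_{ji}$.
\end{proof}

Take $u_0$ and $\lambda_{ji}$ from part $(ii)$ with $\beta=\frac12$. For $\eps>0$, let $\hat g$ be obtained by inserting $X$ in all the charts, with scales $\eps_{ji}=\eps\lambda_{ji}^{1/2}$.

\begin{Proposition}\label{solve}
There are $R_0$ and $\eps_0>0$ with the following property. Let $R\ge R_0$, and let $\eps\colon P\to(0,\eps_0]$ be continuous with
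\[
\|W^+(g)\|_{C^{4,\alpha}(g)}\le\eps^3\quad\text{at each }p .
\]
Then there is a regular family $\hat g_h$ with $h=O(\eps)$.
\end{Proposition}

\begin{proof}
\emph{An approximate solution.} Let $\kappa=1-\chi(r/2\eps)$, which vanishes on the inserted pieces, and put $h_0=\eps^2\kappa u_0$. Then $h_0=O(\eps^2r^{-1/2})$. Lemma~\ref{error} and \eqref{compare} give
\[
W^+(\hat g)=\eps^2\kappa\sum\lambda_{ji}\sigma_{ji}+O(\eps^3r^{-1}),\qquad
D_{\hat g}h_0=\eps^2\kappa D_gu_0+O(\eps^4r^{-5/2}).
\]
The second error includes the derivatives of $\kappa$, which are supported in $r\sim\eps$. The leading terms cancel by the choice of $u_0$, and the terms quadratic in $h_0$ are $O(\eps^4r^{-1})$. Since $r\ge\eps/4$, we obtain
\begin{equation}\label{small}
\|F_{\hat g}(h_0)\|_{3/2}\le C\eps^3 .
\end{equation}

\emph{Varying the scales.} With $\nu$ as in Lemma~\ref{model}$(ii)$, let $\nu_{ji}$ be $\eps_{ji}^{-2}\nu$, placed on the $(j,i)$-th summand and multiplied by $\chi(r)$. Then $\|\nu_{ji}\|_2\le C$, and $\nu_{ji}=\chi b_0+O(\eps r^{-3})$ in the chart. We claim that
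\begin{equation}\label{control}
D_{\hat g}\nu_{ji}=\kappa\,\sigma_{ji}+O(\eps r^{-1}).
\end{equation}
For $r\le4\eps$ both terms are $O(1)$, by \eqref{compare} and $D_X\nu=0$. For $r\ge1$ the claim follows from the first part of \eqref{compare}. In between, we use the exponent relative to $g_{\rm E}$ as the coordinate on conformal classes. This identifies $D_{\hat g}$ with $dF_{\rm E}(a+B)$, up to a term $O(|W^+(\hat g)|)=O(\eps^2)$ which comes from the trivialization of $V$ and is harmless. Since $dF_{\rm E}(B)\nu_{ji}=0$ and $D_{\rm E}b_0=0$ in this region, we must compare
\[
\big(dF_{\rm E}(a+B)-dF_{\rm E}(B)\big)\nu_{ji}\qquad\text{with}\qquad\big(dF_{\rm E}(a)-dF_{\rm E}(0)\big)b_0 .
\]
They differ by $O(|a||B|r^{-2}+|a|\eps r^{-3})=O(\eps r^{-1})$. This proves \eqref{control}.

\emph{A right inverse.} Let $\|\eta\|_{3/2}=1$. Write $\eta=\eta'+\eta''$, with $\eta'$ supported in $r\le2\eps^{1/2}$ and $\eta''$ supported in $r\ge\eps^{1/2}$. On each summand solve $D_Xu'=\eta'$ by Lemma~\ref{model}$(i)$. Rescaling multiplies the norms of $u'$ and $\eta'$ by the same factor, so $\|u'\|_{3/2}\le C$. By Lemma~\ref{bulk}$(i)$, write $\eta''=D_gu''+\sum t_{ji}\sigma_{ji}$.

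Let $\theta'$ equal $1$ for $r\le2\eps^{1/2}$ and $0$ for $r\ge\eps^{1/4}$. Let $\theta''$ equal $1$ for $r\ge\eps^{1/2}$ and $0$ for $r\le\eps^{3/4}$. We take both to be functions of $\log r$ with derivatives $O(|\log\eps|^{-1})$. Put
\[
k=\theta'u'+\theta''u''+\sum t_{ji}\nu_{ji}.
\]
Then $\|k\|_2\le C$. We bound $D_{\hat g}k-\eta$ in the norm $\|\cdot\|_{3/2}$:
\begin{itemize}
\item the derivatives of $\theta'$ and $\theta''$ contribute at most $C|\log\eps|^{-1}$;
\item the differences \eqref{compare} contribute at most $C\eps^{1/2}$;
\item the errors in \eqref{control} contribute at most $C\eps$;
\item the terms $(\kappa-\theta'')t_{ji}\sigma_{ji}$ contribute at most $C\eps^{3/4}$.
\end{itemize}
The charts are disjoint and the norms are suprema, so these bounds do not depend on the number of summands. For small $\eps_0$, a Neumann series gives a right inverse $T$ of $D_{\hat g}$ with
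\[
\|T\eta\|_2\le C\|\eta\|_{3/2}.
\]

\emph{The nonlinear equation.} Consider the map $\eta\mapsto\eta-F_{\hat g}(h_0+T\eta)$ on the ball $\|\eta\|_{3/2}\le2C\eps^3$, where $C$ is the constant in \eqref{small}. On this ball,
\[
h=h_0+T\eta=O\big(\eps^2r^{-1/2}+\eps^3r^{-2}\big)=O(\eps).
\]
The derivative of the map is $(D_{\hat g}-dF_{\hat g}(h))T$. By \eqref{lip}, its norm is at most
\[
C'\sup\, r^{3/2}\big(\eps^2r^{-1/2}+\eps^3r^{-2}\big)r^{-2}\le C''\eps^{1/2}.
\]
For small $\eps_0$ the map is therefore a contraction of the ball. At its fixed point, $F_{\hat g}(h)=0$ and $dF_{\hat g}(h)T$ is invertible. So $\hat g_h$ is regular.
\end{proof}

Where $g_p$ is already anti-self-dual, the proposition allows $\eps$ to tend to zero with $R$ fixed. This connects its solutions to the grafts of the previous section, and gives our first main result.

\begin{Theorem}\label{main}
Let $X$ carry a regular structure which is not conformally flat, for instance $X=\CPb$. Let $(P,Q)$ be a finite CW pair, let $E\to P$ be an $M$-bundle with structure group $\Diff(M,\Delta)$, and let $c$ be a regular family on $E|_Q$. Then for all sufficiently large $n$, the graft $c\#nX$ extends to a regular family on $E\#nX$ over all of $P$.
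\end{Theorem}

\begin{proof}
It is enough to find one $n$, since an extension can be grafted further. Suppose first that $P$ is a disc, possibly a point, and that $Q$ is its boundary. Trivialize $E$. Choose metrics $g_p$ which represent $c$ on $Q$ and are radially constant on a collar of $Q$. Extend them over $P$, using the convexity of the space of metrics.

Since $W^+(R^2g_p)=O(R^{-2})$, we can fix $R\ge R_0$ so that its $C^{4,\alpha}$ norm is at most $\eps_0^3$ for all $p$. This fixes the charts, and their number $n$. Let $\tau$ be given by Proposition~\ref{graft} for the family $c$ and these charts over $Q$.

Choose $\eps\colon P\to(0,\eps_0]$ equal to $\eps_0$ outside the collar and to a small constant $\eps_1$ on $Q$. The hypothesis of Proposition~\ref{solve} holds, because $W^+(g_p)=0$ on the collar. We obtain a regular family $\hat g_h$ over $P$. Over $Q$ we have $h=O(\eps_1)$ and $w\ge\eps_1^{3/4}$, so $\|h\|_*\le C\eps_1^{1/4}$. For small $\eps_1$, the restriction of the family to $Q$ is $\tau$-close. It therefore represents the graft of $c$ at the chosen framed points.

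These framed points are defined over the whole disc $P$, and the space of configurations of $n$ points with oriented frames in $M$ is connected. So the family of framed points is homotopic over $P$ to a constant configuration in $\Delta$. This homotopy identifies our bundle with $E\#nX$. By Proposition~\ref{graft}, it identifies the restriction of our family to $Q$ with $c\#nX$ up to homotopy. Lemma~\ref{smooth} and the homotopy extension property finish this case.

In general, we extend over one cell at a time by pulling back along its characteristic map. This is legitimate because grafting commutes with pullback and successive grafts compose, by Proposition~\ref{graft}.
\end{proof}

\begin{Corollary}\label{contractible}
With $X$ as in Theorem~{\rm\ref{main}}, the following hold.
\begin{enumerate}
\item[$(i)$] $\A(M\#nX)$ is nonempty for large $n$. Every map from a finite complex to $\A(M)$ becomes null-homotopic in $\A(M\#nX)$ for large $n$.
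\item[$(ii)$] For every $\Diff(M,\Delta)$-bundle $E$ over a finite complex and all large $n$, the bundle $E\#nX$ carries a regular family. Its fiberwise twistor space is then a family of compact complex threefolds. Any two regular families on it become homotopic after further grafting.
\end{enumerate}
\end{Corollary}

\begin{proof}
For $(i)$, apply the theorem to the trivial bundle over a point and over the cone on the given complex. For $(ii)$, apply it to the pairs $(P,\varnothing)$ and $(P\times[0,1],P\times\{0,1\})$.
\end{proof}

For $X=\CPb$, the first sentence of $(i)$ gives Taubes's theorem, which was not used in the proof.

\begin{Example}
Take $X=\CPb$.
\begin{enumerate}
\item Two regular twistor spaces become deformation equivalent through twistor spaces after grafting if and only if the underlying oriented four-manifolds become diffeomorphic after blowing up.
\item Every finitely generated subgroup of $\pi_0\Diff(M,\Delta)$ is realized, after blowing up, by the monodromy of a family of regular twistor spaces. To see this, take $P$ to be a wedge of circles. Positive scalar curvature behaves differently. There are simply connected four-manifolds, with arbitrarily many $\CPb$ summands, on which diffeomorphisms move such a metric through infinitely many components \cite{Ru}.
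\end{enumerate}
\end{Example}

\begin{Remark}
The constants $R_0$ and $\eps_0$ depend only on $X$ and on local bounds for the geometry. For example, if $M$ is hyperbolic with injectivity radius at least $1$, then $M\#n\CPb$ has a regular structure as soon as $n\ge C\operatorname{vol}(M)$, for a universal constant $C$. This is the correct order of growth. Indeed, the deformation complex has index $\frac12(15\,\mathsf{e}+29\,\mathrm{sign})$, where $\mathsf e$ is the Euler characteristic \cite{KK}, and so regularity forces $14n\ge15\,\mathsf e(M)-30$.
\end{Remark}

\section{Stable homology of the moduli space of twistor spaces}

We now use Theorem~\ref{main} to compute the homology of moduli spaces. Let $\M(M)$ be the homotopy quotient of $\A(M)$ by $\Diff(M,\Delta)$. Homotopy classes of maps $P\to\M(M)$ correspond to concordance classes of $\Diff(M,\Delta)$-bundles with a regular family. So $\M(M)$ classifies families of regular twistor spaces with a marked disc in the base. It is the analogue of the moduli space of curves with a marked point and tangent vector.

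Grafting gives a natural transformation $[P,\M(M)]\to[P,\M(M\#X)]$ on finite complexes. The homology of a space is the colimit of the homology of the finite complexes mapping to it, so grafting also induces a map on homology.

\begin{Proposition}\label{forget}
Forgetting the conformal structure gives an isomorphism
\[
\colim_n H_*\big(\M(M\#nX);\Z\big)\cong\colim_n H_*\big(B\Diff(M\#nX,\Delta);\Z\big).
\]
\end{Proposition}

\begin{proof}
By Corollary~\ref{contractible}$(ii)$, the natural map
\[
\colim_n\,[P,\M(M\#nX)]\to\colim_n\,[P,B\Diff(M\#nX,\Delta)]
\]
is a bijection for every finite complex $P$.
\end{proof}

Let $\mathrm{MTSO}(4)$ be the Thom spectrum of the negative of the universal bundle over $B{\rm SO}(4)$. We use the following theorem. It is the four-dimensional oriented case of the cited result, whose hypothesis is that $M\to B{\rm SO}(4)$ be $2$-connected.

\begin{Theorem}[{\cite[Theorem~1.5]{GRW}}]\label{grw}
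If $M$ is simply connected and not spin, the Pontryagin--Thom construction gives an isomorphism
\[
\colim_l H_*\big(B\Diff(M\#l(S^2\times S^2),\Delta);\Z\big)\cong H_*\big(\Omega_0^\infty\mathrm{MTSO}(4);\Z\big).
\]
\end{Theorem}

By Corollary~\ref{contractible}$(i)$ for $\CPb$, we may choose $k\ge1$ and a regular structure on
\[
X=(S^2\times S^2)\#k\CPb .
\]
This structure is not conformally flat, because $X$ has nonzero signature. We stabilize with this $X$, so that both $b_2^+$ and $b_2^-$ tend to infinity. Let
\[
\kappa_{a,b}\in H^{4(a+b-1)}\big(\M(M);\Q\big)
\]
be the fiber integral of $c_1^{2a+1}c_2^{\,b}$ over the universal family of twistor spaces, where the $c_i$ are the Chern classes of the fiberwise tangent bundle.

\begin{Theorem}\label{mumford}
Let $M$ be simply connected and let $X=(S^2\times S^2)\#k\CPb$ be as above. Then
\[
\colim_n H_*\big(\M(M\#nX);\Z\big)\cong H_*\big(\Omega_0^\infty\mathrm{MTSO}(4);\Z\big),
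\]
and
\[
\lim_n H^*\big(\M(M\#nX);\Q\big)\cong\Q\big[\,\kappa_{a,b}\ :\ a,b\ge0,\ a+b\ge2\,\big].
\]
\end{Theorem}

\begin{proof}
Stabilization by $S^2\times S^2$ and stabilization by $\CPb$ take place in disjoint parts of $\Delta$, so they commute up to homotopy. The right-hand side of Proposition~\ref{forget} is therefore the double colimit over these two operations. Once one $\CPb$ has been added, Theorem~\ref{grw} computes the colimit over the first. Under the Pontryagin--Thom maps, the second operation is a translation between components of $\Omega^\infty\mathrm{MTSO}(4)$, and so induces an isomorphism. This proves the first statement.

By the Thom isomorphism, the rational cohomology of $\Omega_0^\infty\mathrm{MTSO}(4)$ is a polynomial algebra. Its generators are the fiber integrals of any homogeneous basis of the part of $H^*(B{\rm SO}(4);\Q)=\Q[p_1,e]$ in degrees above four.

The fiberwise tangent bundle of the twistor space splits into a vertical line bundle and a horizontal bundle of rank two. Both have the same first Chern class $x$, which has degree $2$ on the twistor lines. The horizontal bundle has second Chern class $e$, and $x^2=p_1+2e$; see \cite[Section~3.2]{GM}. Hence
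\[
c_1=2x,\qquad c_1^2=4(p_1+2e),\qquad c_2=p_1+3e .
\]
Integrating first over the twistor lines, we see that $\kappa_{a,b}$ is $4^{a+1}$ times the integral of $(p_1+2e)^a(p_1+3e)^b$ over the four-dimensional fibers. For $a+b\ge2$ these monomials form a basis of the required kind.
\end{proof}

\begin{Example}
The stable rational cohomology vanishes in degrees not divisible by four. In degree four it has as a basis the fiber integrals of $c_1^5$, $c_1^3c_2$ and $c_1c_2^2$. The stable groups are finite-dimensional in each degree. So for each $d$ and all large $n$, the classes $\kappa_{a,b}$ with $a+b\ge2$ satisfy no relation of degree at most $d$ on $\M(M\#nX)$ itself.
\end{Example}

\begin{thebibliography}{99}\small

\bibitem{Al} Alp\"oge L., A compact complex threefold fibred by tori over the projective line, and the six-sphere, manuscript, 2026.

\bibitem{AP} Arezzo C., Pacard F., Blowing up K\"ahler manifolds with constant scalar curvature.~II, \emph{Ann. of Math.} \textbf{170} (2009), 685--738.

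\bibitem{AHS} Atiyah M.F., Hitchin N.J., Singer I.M., Self-duality in four-dimensional Riemannian geometry, \emph{Proc. Roy. Soc. London Ser.~A} \textbf{362} (1978), 425--461.

\bibitem{AJ} Atiyah M.F., Jones J.D.S., Topological aspects of Yang--Mills theory, \emph{Comm. Math. Phys.} \textbf{61} (1978), 97--118.

\bibitem{DF} Donaldson S., Friedman R., Connected sums of self-dual manifolds and deformations of singular spaces, \emph{Nonlinearity} \textbf{2} (1989), 197--239.

\bibitem{En} Engel P., Complex structures on $S^6$, arXiv:2609.38442.

\bibitem{Fl} Floer A., Self-dual conformal structures on $l\mathbb{CP}^2$, \emph{J.~Differential Geom.} \textbf{33} (1991), 551--573.

\bibitem{GRW} Galatius S., Randal-Williams O., Homological stability for moduli spaces of high dimensional manifolds.~II, \emph{Ann. of Math.} \textbf{186} (2017), 127--204, arXiv:1601.00232.

\bibitem{GM} Granja G., Milivojevi\'c A., Topology of almost complex structures on six-manifolds, \emph{SIGMA} \textbf{18} (2022), 093, arXiv:2207.12946.

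\bibitem{Gr} Gromov M., Spaces and questions, \emph{Geom. Funct. Anal.} (2000), Special Volume, Part~I, 118--161.

\bibitem{KK} King A.D., Kotschick D., The deformation theory of anti-self-dual conformal structures, \emph{Math. Ann.} \textbf{294} (1992), 591--609.

\bibitem{KS} Kovalev A., Singer M., Gluing theorems for complete anti-self-dual spaces, \emph{Geom. Funct. Anal.} \textbf{11} (2001), 1229--1281.

\bibitem{MW} Madsen I., Weiss M., The stable moduli space of Riemann surfaces: Mumford's conjecture, \emph{Ann. of Math.} \textbf{165} (2007), 843--941.

\bibitem{Po} Poon Y.S., Compact self-dual manifolds with positive scalar curvature, \emph{J.~Differential Geom.} \textbf{24} (1986), 97--132.

\bibitem{Ru} Ruberman D., Positive scalar curvature, diffeomorphisms and the Seiberg--Witten invariants, \emph{Geom. Topol.} \textbf{5} (2001), 895--924.

\bibitem{Se} Segal G., The topology of spaces of rational functions, \emph{Acta Math.} \textbf{143} (1979), 39--72.

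\bibitem{T89} Taubes C.H., The stable topology of self-dual moduli spaces, \emph{J.~Differential Geom.} \textbf{29} (1989), 163--230.

\bibitem{T92} Taubes C.H., The existence of anti-self-dual conformal structures, \emph{J.~Differential Geom.} \textbf{36} (1992), 163--253.

\end{thebibliography}
\end{document}
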